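# Deterministic approximation of the volume of a polytope within a subexponential factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the volume of an explicitly given $n$-dimensional polytope within a factor $(1+\varepsilon)^n$. The polytope may be given by $m$ facets, by $m$ vertices, or by any extended formulation with $m$ inequalities. For fixed $\varepsilon$, the running time is polynomial when $m=O(n)$ and quasipolynomial in general. Previous deterministic algorithms with this guarantee take exponential time, which is unavoidable with only a membership oracle. We also show that, for extended formulations, achieving a factor $\exp(n^{1-c})$ in quasipolynomial time would derandomise Boolean formulas.

## 1. Introduction

Dyer, Frieze and Kannan [DFK] gave a randomised polynomial-time approximation scheme for the volume of a convex body. No deterministic algorithm can do the same with a membership oracle [E, BF1]. Even a factor $(1+\varepsilon)^n$ requires exponentially many queries [BF2].

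These lower bounds do not apply to explicitly given polytopes, and Lovász [L] remarked in 1986 that much better algorithms might exist for them. The question has been raised repeatedly since [BR, GS, GN]. As Guo and N [GN] observe, the known deterministic methods "either require exponential time or yield exponential approximation".

### Previous results

To our knowledge, the best deterministic results are the following.

* **Polynomial time.** Ellipsoidal rounding gives a factor $n^{O(n)}$ [GLS]. For a polytope with $m$ facets, combining it with the volume inequalities of [B, CP, G] gives $(C\log(2m/n))^{n/2}$. Barvinok and Rudelson [BR] obtain $C^{m-n}$, with $C\approx4.89$ when $m-n$ is large. All these factors are exponential already for $m=2n$.
* **Factor $(1+\varepsilon)^n$.** Dadush and Vempala [DV] and Dadush [D] achieve this in time $(1+1/\varepsilon)^{O(n)}$.
* **Special families.** Approximation schemes are known for, among others, truncated independent set and matching polytopes [GS, BeR, GN] and cubes cut by a fixed number of constraints [T].

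### New results

The input is a bounded rational polyhedron $Q$, described by $m$ inequalities and any number of equations, and a rational linear map $\pi$ such that $K=\pi(Q)\subset\mathbb R^n$ has nonempty interior. Let $L$ be the bit length of the input. This covers polytopes with $m$ facets ($Q=K$), convex hulls of $m$ points ($Q$ is a simplex), and zonotopes ($Q$ is a cube).

**Theorem 1.** There is a deterministic algorithm that, given such an input and $\varepsilon\in(0,1)$, outputs $\widehat V$ with
$$(1+\varepsilon)^{-n}\operatorname{vol}K\le\widehat V\le(1+\varepsilon)^n\operatorname{vol}K$$
in time $L^{O(1)}(n+1)^{O(k^{13})}$, where $k=O\big(\frac1\varepsilon\log\frac{2m}{\varepsilon n}\big)$.

**Corollary 2.** Fix $\varepsilon>0$ and $c>0$. The following can be done deterministically.

1. If $m=O(n)$, approximate $\operatorname{vol}K$ within $(1+\varepsilon)^n$ in polynomial time.
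2. For every $m$, approximate $\operatorname{vol}K$ within $(1+\varepsilon)^m$ in polynomial time.
3. For every $m$, approximate $\operatorname{vol}K$ within $\exp(n/\log^c n)$ in quasipolynomial time.
4. Approximate the number of linear extensions of an $n$-element poset within $\exp(n/\log^c n)$ in quasipolynomial time.

So the oracle barrier does not hold for explicit polytopes. The next theorem shows that, in this generality, the exponent $n^{1-o(1)}$ in item 3 cannot be lowered to $n^{1-c}$ without a major derandomisation result.

**Theorem 3.** Suppose that, for some $c>0$, a deterministic quasipolynomial-time algorithm approximates $\operatorname{vol}K$ within $\exp(n^{1-c})$ on all inputs as above. Then the acceptance probability of any Boolean formula can be approximated within $\pm0.02$ in deterministic quasipolynomial time.

By the work of Murray and Williams [MW], that conclusion implies $\mathsf{NQP}\not\subseteq\mathsf{NC}^1$ (nonuniform).

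We do not obtain polynomial time with factor $(1+\varepsilon)^n$ when $m/n$ is unbounded. Also, Theorem 3 uses projections, so it says nothing against an FPTAS for polytopes given by their facets. Both questions remain open.

### The idea

Our approach resembles the method of *certifying a coupling*. Chen, Feng, Guo, Zhang and Zou [CFGZZ], building on Moitra [M], developed it for spin systems. They consider a coupling that matches conditional marginals one coordinate at a time, and which the algorithm cannot compute. They truncate it and write a small linear program that the truncated coupling satisfies. "Overflow" constraints limit the damage from truncation, and every feasible solution certifies an estimate.

We work with the Knothe–Rosenblatt coupling [Kn, Ro] of a Gaussian vector with a uniform point of $K$. This coupling also matches conditional marginals one coordinate at a time, and its expected log-Jacobian determines the volume.

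In [CFGZZ], truncation is justified by a decay hypothesis, coupling independence. Here we create the decay by applying Gaussian noise at rate $t$ to the coupling map. By convexity the map still takes values in $K$, and by concavity its expected log-Jacobian drops by only $O(tn)$. The map is now close to a low-degree polynomial, so we can search for it with a convex program.

## 2. Preliminaries

After polynomial-time preprocessing (restrict to the affine hull of $Q$ and change coordinates), we may assume that
$$Q=\{z\in\mathbb R^d: s_j(z)\ge0\text{ for }j=1,\dots,m\}$$
is full-dimensional, that each *slack* $s_j$ is a nonconstant affine function, and that $\pi$ keeps the first $n$ coordinates. In particular $m>n$.

**Parameters.** Put
$$t=\frac1{\lceil100/\varepsilon\rceil},\quad W=\Big\lceil\frac m{nt}\Big\rceil,\quad k=\frac{120\lceil\log_2W\rceil}{t},\quad\lambda=k^{-2},\quad\rho=e^{-t}.$$
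Then $W\ge1/t\ge100$, $\;m/W\le tn$, $\;k>5\cdot10^4$ and $e^{-tk}\le W^{-120}$.

For $N\in\mathbb Z_{\ge0}^m$, write $|N|=\sum_jN_j$ and $w(N)=(1-W^{-2})^mW^{-2|N|}$. These weights sum to one. Since $2+2\log W\le W$, every random or fixed $N$ satisfies
$$\mathbb E|N|\le m/W^2\quad\Longrightarrow\quad\mathbb E[-\log w(N)]\le m/W\le tn.\tag{1}$$

**Gaussian space.** Let $g$ be a standard Gaussian vector in $\mathbb R^n$, with law $\gamma$. Write $\bar f=\mathbb Ef(g)$, and write $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Functions on $\mathbb R^n$ are evaluated at $g$ unless stated otherwise. We use $a_\pm=\max(\pm a,0)$. Differential entropy is denoted by $h$, and $h_0=h(g)=\frac n2\log(2\pi e)$.

Let $\hat f(\beta)$ be the coefficients of $f$ in the orthonormal Hermite basis $(H_\beta)$, and let $\Pi_k$ be the projection onto degree at most $k$. The noise operator
$$P_\theta f(x)=\mathbb Ef\big(\theta x+\sqrt{1-\theta^2}\,g\big)$$
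multiplies $\hat f(\beta)$ by $\theta^{|\beta|}$. We use two standard forms of hypercontractivity [O]:
$$\|P_\theta f\|_2\le\|f\|_{1+\theta^2},\qquad\|f\|_q^2\le\sum_\beta(q-1)^{|\beta|}|\hat f(\beta)|^2\quad(q\ge2).\tag{2}$$
By Minkowski's inequality, the second also holds for functions with values in a Euclidean space.

**Jets.** For smooth $f$, define
$$Jf(x)=\Big(\frac{\lambda^{|\alpha|}\partial^\alpha f(x)}{\sqrt{\alpha!}}\Big)_{\alpha\in\mathbb Z_{\ge0}^n},\qquad Rf(x)=\Big(\sum_{\alpha\ne0}(Jf(x))_\alpha^2\Big)^{1/2}.$$
Thus $|Jf|^2=f^2+(Rf)^2$. For each $x$, the map $f\mapsto Rf(x)$ is a seminorm that vanishes on constants. Since $\|\partial^\alpha f\|_2^2/\alpha!=\sum_\beta\binom\beta\alpha\hat f(\beta)^2$, we have
$$\|f\|_2^2+\|Rf\|_2^2=\sum_\beta(1+\lambda^2)^{|\beta|}\hat f(\beta)^2.\tag{3}$$

## 3. A finite substitute for the Gaussian

Put $q=2k^2$, $r=kq$ and $\eta=k^{-5}$. We first construct a finitely supported random vector $Y\in\mathbb Q^n$, with rational probabilities, whose moments of degree at most $r$ equal those of $g$.

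In one dimension, take the $r+1$ Gauss–Hermite nodes. Their weights and pairwise distances are at least $2^{-\mathrm{poly}(r)}$. Round the nodes to $\mathrm{poly}(r)$ bits and solve the Vandermonde system for the moments of degrees $0,\dots,r$. The resulting weights are rational and still positive.

Now add coordinates one at a time. At each step take the product with the one-dimensional law, and pass to a basic feasible solution of the moment equations. This yields $Y$, with at most $\binom{n+r}r\le(n+1)^r$ atoms, in time $(n+1)^{O(r)}$.

Let $\mathcal D$ be the law of $\eta(Y_1+\dots+Y_{k^{10}})$, where the $Y_i$ are independent copies of $Y$. It has at most $(n+1)^{2k^{13}}$ atoms, and it also matches the moments of $\gamma$ up to degree $r$.

Generators of this form are due to Kane [Ka]. The proof below adapts the local concentration arguments of [OSTK, KM]. Because it allows a margin $Rp$, it achieves an error exponentially small in $k$.

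**Lemma 4 (transfer).** Let $p$ be a polynomial of degree at most $k$, let $a\in\{0,1\}$, and let $(\mu,\mu')$ be $(\gamma,\mathcal D)$ or $(\mathcal D,\gamma)$. There is a coupling of $x\sim\mu$ and $x'\sim\mu'$ such that
$$\Big\|\big[(p-(a+1)Rp)(x)-(p-aRp)(x')\big]_+\Big\|_2\le W^{-30}\|p\|_2 .$$

*Proof.* We may assume that $p$ is nonconstant. Then $Jp$ never vanishes.

*Step 1: the jet is locally concentrated.* Fix any $x_0\in\mathbb R^n$. Let $p^*=\mathbb Ep(\cdot+\eta g)$, which is a nonzero polynomial. Put
$$J^*=Jp^*(x_0)\neq0,\qquad U(y)=\frac{Jp(x_0+\eta y)-J^*}{|J^*|}.$$
We have the Hermite expansion
$$\partial^\alpha p(x_0+\eta g)=\sum_\beta\frac{\eta^{|\beta|}}{\sqrt{\beta!}}\,\partial^{\alpha+\beta}p^*(x_0)\,H_\beta(g).$$
Applying (2) and grouping terms by $\alpha+\beta$ gives
$$\|U(g)\|_q^2\le\sum_\alpha\frac{(J^*_\alpha)^2}{|J^*|^2}\Big[\Big(1+\frac{q\eta^2}{\lambda^2}\Big)^{|\alpha|}-1\Big]\le(1+2k^{-4})^k-1\le4k^{-3}.\tag{4}$$

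*Step 2: a smooth test.* Let $c_i=i/\sqrt{1+i^2}$. Then $p\ge iRp$ if and only if $p/|Jp|\ge c_i$. Also $c_{a+1}-c_a>0.18$.

For $u\in[-1,1]$, let $\phi(u)$ be the probability that the average of $q$ independent signs with mean $u$ is at least $(c_a+c_{a+1})/2$. By Hoeffding's inequality, $\phi(u)$ is within $e^{-k^2/125}$ of $0$ for $u\le c_a$, and of $1$ for $u\ge c_{a+1}$. By the binomial formula, $\phi$ is a polynomial with $|\phi(u)|\le3^q$ for complex $|u|\le2$.

For a nonzero jet $v$, set $\Psi(v)=\phi(v_0/|v|)\in[0,1]$. For real unit vectors $\mathbf e,v$, the function
$$s\mapsto\Psi(\mathbf e+sv)=\phi\Big(\frac{\mathbf e_0+sv_0}{\sqrt{1+2s\langle\mathbf e,v\rangle+s^2}}\Big)$$
is holomorphic on $|s|\le1/4$, where the argument of $\phi$ has modulus at most $2$. By Cauchy's estimate, the degree-$j$ Taylor term of $v\mapsto\Psi(\mathbf e+v)$ is at most $3^q(4|v|)^j$ in absolute value. So its Taylor polynomial $\Psi_{<q}$ of degree $q-1$ satisfies
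$$|\Psi(\mathbf e+v)-\Psi_{<q}(v)|\le3^{q+1}(8|v|)^q\qquad(v\ne-\mathbf e).\tag{5}$$
For $|v|\le1/8$, this follows by summing the tail of the series. For $|v|>1/8$, bound the two terms separately.

*Step 3: hybrid argument.* Take $\mathbf e=J^*/|J^*|$, so that $\Psi(Jp(x_0+\eta y))=\Psi(\mathbf e+U(y))$. Both $\Psi_{<q}(U(y))$ and $|U(y)|^q$ are polynomials in $y$ of degree at most $r$. Their expectations are therefore the same for $y=Y$ and $y=g$. By (4) and (5),
$$\big|\mathbb E\Psi(Jp(x_0+\eta Y))-\mathbb E\Psi(Jp(x_0+\eta g))\big|\le6(48k^{-3/2})^q\le e^{-q}.$$
This holds for every $x_0$, so we can replace the $k^{10}$ summands of $\mathcal D$ by Gaussians one at a time. Since $k^{10}e^{-q}+2e^{-k^2/125}\le e^{-20k}$, we obtain
$$\Pr_\mu[p-(a+1)Rp\ge\tau]\le\Pr_{\mu'}[p-aRp\ge\tau]+e^{-20k}\tag{6}$$
for $\tau=0$. Applying this to $p-\tau$ gives (6) for every real $\tau$.

*Step 4: the coupling.* Couple the two random variables in (6) by their quantile functions, shifting the second quantile cyclically by $e^{-20k}$. The first variable then exceeds the second with probability at most $e^{-20k}$. Extend this to a coupling of $x$ and $x'$ using conditional distributions.

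Both variables are bounded in absolute value by $3|Jp|$. By moment matching, (2) and (3), we have $\|Jp\|_4\le2^k\|p\|_2$ under either law. By Hölder's inequality, the norm in the lemma is at most $e^{-5k}\cdot6\cdot2^k\|p\|_2\le W^{-30}\|p\|_2$. ∎

## 4. The convex program

The first set of variables consists of the coefficients of a polynomial map $z:\mathbb R^n\to\mathbb R^d$ of degree at most $k$. We require $z$ to be *triangular*: for $i\le n$, the coordinate $z_i(x)$ depends only on $x_1,\dots,x_i$.

The map determines $m+n$ *test polynomials*, each an affine function of the variables:
$$\sigma_j=s_j\circ z\quad(j\le m),\qquad p_i=\partial_iz_i\quad(i\le n).$$
Set $M_p=W^4$ if $p$ is one of the $\sigma_j$, and $M_p=W^{16}$ if $p$ is one of the $p_i$.

For each test polynomial $p$ and each atom $x$ of $\mathcal D$, there is a further variable $y_p(x)>0$. It represents a claimed lower bound on $p$ near $x$. The program is:

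> Maximise
> $$F=h_0+\sum_{i=1}^n\mathbb E_{x\sim\mathcal D}\log y_{p_i}(x)$$
> subject to the following constraints for every test polynomial $p$:
> $$\|p\|_2\le M_p\,\bar p,\tag{C1}$$
> $$\big\|(y_p-p+Rp)_+\big\|_{L^2(\mathcal D)}\le W^{-10}\,\bar p.\tag{C2}$$

The objective is concave and the constraints are convex. Constraint (C2) plays the role of the overflow constraints of [CFGZZ]. The next two sections show that the optimal value is $\log\operatorname{vol}K\pm O(tn)$.

## 5. Soundness

A feasible map $z$ need not take values in $Q$. The next lemma shows that small violations cannot add much entropy.

**Lemma 5.** Let $z^0\in Q$, and let $Z$ be a random vector in $\mathbb R^d$ with $\mathbb E[s_j(Z)_-]\le W^{-3}s_j(z^0)$ for all $j$. If $\pi Z$ has a density and finite entropy, then
$$h(\pi Z)\le\log\operatorname{vol}K+3tn .$$

*Proof.* For $u\in\mathbb R^m$, let $Q_u=\{z:s_j(z)\ge-u_j\text{ for all }j\}$ and $V(u)=\operatorname{vol}\pi(Q_u)$. Each $Q_u$ is bounded. By the Brunn–Minkowski inequality, $\log V$ is concave on the open convex set of those $u$ for which $Q_u$ has nonempty interior. This set contains $\mathbb R^m_{\ge0}$.

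Let $f$ be a supergradient at $0$, so that
$$\log V(u)\le\log\operatorname{vol}K+\langle f,u\rangle.\tag{7}$$
Since $V$ is nondecreasing, $f\ge0$.

Write $s^0=(s_j(z^0))_j$. For $0<\theta<1$ we have $Q_{-\theta s^0}=\theta z^0+(1-\theta)Q$. So (7) gives $n\log(1-\theta)\le-\theta\langle f,s^0\rangle$. Letting $\theta\to0$ yields
$$\langle f,s^0\rangle\le n.\tag{8}$$

For $N\in\mathbb Z^m_{\ge0}$, put $u(N)_j=(N_j+1)s^0_j/W$. Consider the probability density
$$\psi(x)=\sum_Nw(N)\,\frac{\mathbf 1[x\in\pi(Q_{u(N)})]}{V(u(N))}.$$
Now take the random vector $N$ with $N_j=\lfloor Ws_j(Z)_-/s^0_j\rfloor$, and $N_j=0$ if $s_j^0=0$. Then $Z\in Q_{u(N)}$ almost surely, and $\mathbb EN_j\le W^{-2}$. Gibbs' inequality, together with (1), (7) and (8), gives
$$\begin{aligned}h(\pi Z)\le-\mathbb E\log\psi(\pi Z)&\le\mathbb E[-\log w(N)]+\mathbb E\log V(u(N))\\&\le tn+\log\operatorname{vol}K+\frac{1+W^{-2}}W\,n .\end{aligned}$$
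The last term is at most $2tn$. ∎

**Proposition 6.** Every feasible solution satisfies $F\le\log\operatorname{vol}K+4tn$.

*Proof.* By (C1), $\bar p\ge0$ for every test polynomial. Hence $z^0:=\bar z$ lies in $Q$, and $s_j(z^0)=\bar\sigma_j$. Moreover $\bar p_i>0$. Otherwise (C1) would give $p_i=0$, and (C2) would contradict $y_{p_i}>0$.

Apply Lemma 4 with $(\mu,\mu')=(\mathcal D,\gamma)$ and $a=0$, and use (C1) and (C2). For each test polynomial $p$, we obtain a coupling of $x\sim\mathcal D$ with $g$ such that
$$\|(y_p(x)-p(g))_+\|_2\le2W^{-10}\bar p .$$
Since $y_p>0$, this implies
$$\|p_-\|_2\le2W^{-10}\bar p.\tag{9}$$
Using $\log y\le\log v+(y-v)_+/v$ with $v=p_i(g)_++W^{-8}\bar p_i$, it also implies
$$\mathbb E_{\mathcal D}\log y_{p_i}\le\mathbb E\log\big(p_i(g)_++W^{-8}\bar p_i\big)+2W^{-2}.\tag{10}$$

We now modify $z$ so that its diagonal derivatives are positive. Define $e_i(g_1,\dots,g_i)$ by
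$$\partial_ie_i=(p_i)_-/\bar p_i,\qquad\mathbb E[e_i\mid g_1,\dots,g_{i-1}]=0 .$$
The $e_i$ are martingale differences, so they are orthogonal. The one-dimensional Gaussian Poincaré inequality and (9) give $\|e_i\|_2\le2W^{-10}$.

Let $B=\mathbb E\nabla z(g)\in\mathbb R^{d\times n}$. Its first $n$ rows form a lower triangular matrix with diagonal $(\bar p_i)$. Set
$$Z=z(g)+B\big(W^{-8}g+e(g)\big).$$
For $i\le n$, the coordinate $Z_i$ depends only on $g_1,\dots,g_i$, and
$$\partial_iZ_i=(p_i)_++W^{-8}\bar p_i .$$
So, with $g_1,\dots,g_{i-1}$ fixed, $Z_i$ is an increasing $C^1$ bijective function of $g_i$. The chain rule for entropy and (10) give
$$h(\pi Z)=h_0+\sum_i\mathbb E\log\partial_iZ_i\ge F-tn ,$$
and this entropy is finite.

It remains to check the hypothesis of Lemma 5. We have
$$s_j(Z)=\sigma_j(g)+\langle v_j,\,W^{-8}g+e(g)\rangle,\qquad v_j=\mathbb E\nabla\sigma_j(g).$$
The entries of $v_j$ are the degree-one Hermite coefficients of $\sigma_j$. Hence $|v_j|\le\|\sigma_j\|_2\le W^4\bar\sigma_j$. By (9) and the orthogonality of the $e_i$,
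$$\mathbb E[s_j(Z)_-]\le\big(2W^{-10}+W^4(W^{-8}+2W^{-10})\big)\bar\sigma_j\le W^{-3}\bar\sigma_j .$$
Lemma 5 now gives $F-tn\le\log\operatorname{vol}K+3tn$. ∎

## 6. Completeness

We first show that noise turns nonnegativity into a property that survives truncation.

**Lemma 7.** Let $f\ge0$ be in $L^2(\gamma)$, and let $p=\Pi_{k'}P_\rho f$ with $k'\in\{k-1,k\}$. Then
$$\big\|\big[(1-t)P_\rho f-(p-2Rp)\big]_+\big\|_2\le W^{-30}\|f\|_2 .$$

*Proof.* Put $\xi=W^{-30}$ and $f_x(y)=f(\rho x+\sqrt{1-\rho^2}\,y)$. Let
$$\theta=\frac{\lambda\rho}{\sqrt{1-\rho^2}}\le\frac{\lambda}{\sqrt{2t}},\qquad\theta_1=\frac1{\sqrt{2\log(1/\xi)}}\ge\sqrt{\frac2{tk}} .$$
Then $\theta/\theta_1\le k^{-3/2}\le t/(2e)$.

Differentiating the Gaussian kernel gives $(JP_\rho f(x))_\alpha=\theta^{|\alpha|}\hat f_x(\alpha)$. So by (2),
$$RP_\rho f(x)\le\frac\theta{\theta_1}\|P_{\theta_1}f_x\|_2\le\frac t{2e}\|f_x\|_{1+\theta_1^2}.$$
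Let $a=2\theta_1^2/(1+\theta_1^2)$, so that $\xi^{-a}\le e$. By Hölder's inequality,
$$\|f_x\|_{1+\theta_1^2}\le\|f_x\|_1^{1-a}\|f_x\|_2^{a}\le e\big(\|f_x\|_1+\xi\|f_x\|_2\big).$$
Since $f\ge0$, we have $\|f_x\|_1=P_\rho f(x)$. Therefore
$$2RP_\rho f\le tP_\rho f+t\xi\sqrt{P_\rho(f^2)} .$$

Let $f'=P_\rho f-p$. Since $(1+\lambda^2)\rho^2\le e^{-t}$, identity (3) gives
$$\|f'\|_2^2+\|Rf'\|_2^2\le e^{-tk}\|f\|_2^2\le\xi^4\|f\|_2^2 .$$
Because $R$ is a seminorm,
$$(1-t)P_\rho f-(p-2Rp)\le t\xi\sqrt{P_\rho(f^2)}+|f'|+2Rf' .$$
The right side has $L^2$ norm at most $(t\xi+3\xi^2)\|f\|_2\le\xi\|f\|_2$. ∎

To satisfy (C1), we pass to a part of $Q$ on which no slack varies too much.

**Lemma 8.** There is a polytope $Q'\subseteq Q$ such that $K'=\pi(Q')$ satisfies
$$\log\operatorname{vol}K'\ge\log\operatorname{vol}K-tn+n\log(1-t),$$
and, for every $j$,
$$\max_{Q'}s_j\le W^3\min_{Q'}s_j,\qquad\min_{Q'}s_j\ge\frac tm\max_Qs_j .$$

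*Proof.* Let $z^*$ maximise $\sum_j\log s_j$ on $Q$, and put $s_j^*=s_j(z^*)$. The gradient vanishes at $z^*$, so
$$\sum_js_j(z)/s_j^*=m\quad\text{for all }z .$$
Hence $Q$ is covered by the cells
$$C_N=\Big\{z\in Q:\ N_j\le\frac{s_j(z)}{W^2s_j^*}\le N_j+1\text{ for all }j\Big\},\qquad |N|\le m/W^2 .$$
Each such $N$ has $w(N)\ge e^{-tn}$ by (1), so there are at most $e^{tn}$ cells. Choose one with $\operatorname{vol}\pi(C_N)\ge e^{-tn}\operatorname{vol}K$, and set $Q'=(1-t)C_N+tz^*$. This gives the volume bound.

On $Q'$, the quantity $s_j/s_j^*$ lies between $(1-t)W^2N_j+t$ and $W^2(N_j+1)$. The ratio of these bounds is at most $W^2/t\le W^3$. Finally, $s_j\ge ts_j^*$ on $Q'$, while $s_j\le ms_j^*$ on $Q$. ∎

**Proposition 9.** There is a feasible solution with $F\ge\log\operatorname{vol}K-6tn$. It satisfies (C1) and (C2) even with their right sides multiplied by $3/4$.

*Proof.*

*Step 1: the coupling.* Let $T$ be the Knothe–Rosenblatt map from $\gamma$ to the uniform law on $K'$. That is, $T_i(g_1,\dots,g_i)$ is the increasing function of $g_i$ whose law is the conditional law of the $i$th coordinate, given that the earlier coordinates equal $T_1,\dots,T_{i-1}$.

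These conditional densities are log-concave, so they are positive and continuous in the interiors of their supports. Hence $T_i$ is bounded, and it is $C^1$ in $g_i$ with $0<\partial_iT_i\in L^1(\gamma)$. The product $\prod_i\partial_iT_i$ equals $\operatorname{vol}K'$ times the Gaussian density. Therefore
$$h_0+\sum_i\mathbb E\log\partial_iT_i=\log\operatorname{vol}K'.\tag{11}$$
Let $\zeta(g)$ be the point of least norm in $Q'\cap\pi^{-1}(T(g))$.

Write $\operatorname{Cov}T=\Lambda\Lambda^{\mathsf T}$, where $\Lambda$ is lower triangular with positive diagonal. The coordinates of $\omega=\Lambda^{-1}(T-\bar T)$ are orthonormal and have mean zero. Let $A=\mathbb E[\zeta\omega^{\mathsf T}]\in\mathbb R^{d\times n}$. Its first $n$ rows form $\Lambda$. Define
$$z(x)=\Pi_kP_\rho P_\rho\zeta(x)+W^{-15}Ax .$$
This map is triangular and has degree at most $k$.

In Steps 2 and 3, we verify (C1) for each test polynomial $p$ and find a function $G_p\ge0$ with
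$$\|[G_p-(p-2Rp)]_+\|_2\le4W^{-12}\bar p.\tag{12}$$

*Step 2: slacks.* Put $f_j=P_\rho(s_j\circ\zeta)\ge0$. Then $\sigma_j=\Pi_kP_\rho f_j+\ell_j$, where
$$\ell_j(x)=W^{-15}\big\langle\mathbb E[s_j(\zeta)\,\omega],x\big\rangle .$$
We have $\bar\sigma_j=\mathbb Es_j(\zeta)$, so Lemma 8 gives $\|f_j\|_2\le\|s_j(\zeta)\|_2\le W^3\bar\sigma_j$. By Bessel's inequality,
$$\|R\ell_j\|_2\le\|\ell_j\|_2\le W^{-12}\bar\sigma_j .$$
Thus $\|\sigma_j\|_2\le2W^3\bar\sigma_j\le\frac34W^4\bar\sigma_j$. Lemma 7 gives (12) with $G_{\sigma_j}=(1-t)P_\rho f_j$.

*Step 3: diagonal derivatives.* Put $v_i=\rho\,\partial_iP_\rho T_i$. Integration by parts gives $v_i=\rho^2P_\rho(\partial_iT_i)\ge0$. Also
$$p_i=\Pi_{k-1}P_\rho v_i+W^{-15}\Lambda_{ii},\qquad\text{so}\qquad\bar p_i\ge W^{-15}\Lambda_{ii}.$$
The difference $T_i-\Lambda_{ii}\omega_i$ depends only on $g_1,\dots,g_{i-1}$. Hence $\sum_{\beta:\beta_i\ge1}\hat T_i(\beta)^2\le\Lambda_{ii}^2$, and
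$$\|v_i\|_2^2\le\sum_\beta\beta_i\,\rho^{2|\beta|}\hat T_i(\beta)^2\le\Lambda_{ii}^2/t\le W\Lambda_{ii}^2 .$$
Thus both $\|v_i\|_2$ and $\|p_i\|_2$ are at most $2\sqrt W\Lambda_{ii}\le\frac34W^{16}\bar p_i$.

Adding a positive constant to $p$ only increases $p-2Rp$. So Lemma 7 gives (12) with $G_{p_i}=(1-t)P_\rho v_i$. By Jensen's inequality,
$$\mathbb E\log G_{p_i}\ge\mathbb E\log\partial_iT_i-2t+\log(1-t).\tag{13}$$

*Step 4: passing to $\mathcal D$.* Apply Lemma 4 with $(\mu,\mu')=(\gamma,\mathcal D)$ and $a=1$. With (12) and (C1), it gives a coupling of $g$ and $x\sim\mathcal D$ such that
$$\|[G_p(g)-(p-Rp)(x)]_+\|_2\le5W^{-12}\bar p.\tag{14}$$
Set
$$y_p=(p-Rp)_++\tfrac12W^{-10}\bar p .$$
Since $G_p\ge0$, (14) implies $\|(p-Rp)_-\|_{L^2(\mathcal D)}\le5W^{-12}\bar p\le\frac14W^{-10}\bar p$. So (C2) holds with the factor $3/4$.

Using $\log G\le\log y+(G-y)_+/y$, (14) also gives
$$\mathbb E_{\mathcal D}\log y_{p_i}\ge\mathbb E\log G_{p_i}-10W^{-2}.$$
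Combining this with (13), (11) and Lemma 8,
$$F\ge\log\operatorname{vol}K-n\big(3t-2\log(1-t)+10W^{-2}\big)\ge\log\operatorname{vol}K-6tn.\qquad∎$$

## 7. The algorithm

*Proof of Theorem 1.* Represent $z$ in the monomial basis. The program has size $L^{O(1)}(n+1)^{O(k^{13})}$ and can be written down in that time. It remains to check that it can be solved in the bit model.

Consider the solution from Proposition 9. By the standard bounds for rational polytopes, $\operatorname{vol}K$ and each $\max_Qs_j$ are at least $2^{-\mathrm{poly}(L)}$, and all points of $Q$ have norm at most $2^{\mathrm{poly}(L)}$. Lemma 8 then bounds each $\bar\sigma_j$ from below. Since Gaussians maximise entropy for a given covariance,
$$\prod_i\Lambda_{ii}\ge e^{-h_0}\operatorname{vol}K'.$$
Each $\Lambda_{ii}$ is at most the diameter of $K$, so this bounds each $\Lambda_{ii}$, and hence each $\bar p_i$, from below.

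We can therefore fix an integer $\Gamma=\mathrm{poly}(L,k)$, with $2^{-\Gamma}\le tn$, such that this solution has the following properties:

* its coefficients lie in $[-2^\Gamma,2^\Gamma]$;
* its $y$-variables lie in $[2^{-\Gamma},2^\Gamma]$;
* it satisfies (C1) and (C2) with additive slack at least $2^{-\Gamma}$.

Restrict the variables to this box. For a number $\theta$, let $\Phi_\theta$ be the maximum of $\theta-F$ and of all the differences "left side minus right side" in (C1) and (C2). Extend the logarithm linearly below $2^{-\Gamma}$. Then $\Phi_\theta$ is convex and $2^{\mathrm{poly}(L,k)}$-Lipschitz, and it can be evaluated efficiently to any precision.

The ellipsoid method [GLS, §4.3] computes the minimum of $\Phi_\theta$ over the box to within $2^{-\Gamma-2}$, in time polynomial in $\Gamma$ and the size of the program. *Accept* $\theta$ if the computed value is at most $-2^{-\Gamma-1}$.

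* If $\theta$ is accepted, there is a feasible solution with $F\ge\theta$. By Proposition 6, $\theta\le\log\operatorname{vol}K+4tn$.
* If $\theta\le\log\operatorname{vol}K-7tn$, Proposition 9 shows that the minimum is at most $-2^{-\Gamma}$. So $\theta$ is accepted.

Since $|\log\operatorname{vol}K|\le\mathrm{poly}(L)$, we can try all relevant multiples of $tn$. The largest accepted $\theta$ is within $8tn\le0.08\varepsilon n$ of $\log\operatorname{vol}K$. Output a rational number within a factor $e^{tn}$ of $e^\theta$. ∎

*Proof of Corollary 2.* Items 1 and 3 follow by substitution in Theorem 1.

For item 2, apply item 1 with a smaller $\varepsilon$ to $K\times[0,1]^m$. This polytope has the same volume as $K$, has dimension between $m$ and $2m$, and is described by $3m$ inequalities.

For item 4, the number of linear extensions is $n!$ times the volume of the order polytope [S], which has $O(n^2)$ facets. ∎

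## 8. The barrier

*Proof of Theorem 3.* Let $\mathcal F$ be a formula with $S$ leaves on $N\le S$ variables, with negations only at the leaves. We build a polytope whose volume determines its acceptance probability.

For $y\in[0,1]^N$, evaluate a literal as $y_i$ or $1-y_i$, an AND gate as a minimum, and an OR gate as a sum. Let $f(y)$ be the minimum of $1$ and the value at the root. Then:

* $f$ takes values in $[0,1]$ and agrees with $\mathcal F$ on $\{0,1\}^N$;
* $f$ is $S$-Lipschitz in the $\ell_1$ norm;
* $f(y)$ is the maximum of a linear program with one variable per gate, whose constraints are jointly linear in $y$ and the gate variables.

Put $\Omega=100SN$. For $x\in[-1,1]^N$, define
$$\psi(x)=\max_{y\in[0,1]^N}\Big[\Omega\sum_ix_i(2y_i-1)+f(y)\Big].$$
Let $y^*_i=\mathbf 1[x_i>0]$. The expression in brackets equals
$$\Omega|x|_1-2\Omega\sum_i|x_i|\,|y_i-y^*_i|+f(y).$$
So $\psi(x)-\Omega|x|_1$ always lies in $[0,1]$, and it equals $\mathcal F(y^*)$ whenever all $|x_i|\ge S/(2\Omega)$. For uniform $x$, this condition fails with probability at most $1/200$. Hence
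$$\big|\mathbb E\psi-\Omega N/2-\Pr[\mathcal F=1]\big|\le1/200 .$$

Let $H=\Omega N+2$ and
$$K=\{(x,u):x\in[-1,1]^N,\ \psi(x)\le u\le H\}.$$
The value $\psi(x)$ is the maximum of a linear program in which $x$ appears only in the objective. By duality,
$$\psi(x)=\min\{\langle b,v\rangle:v\ge0,\ Cv=o(x)\},$$
where $b$ and $C$ are fixed and $o$ is affine. The minimum is attained at a basic solution, whose entries are at most $2^{\mathrm{poly}(S)}$ uniformly in $x$. Thus $K$ is the projection of an explicit bounded polyhedron of size $\mathrm{poly}(S)$.

We have $\operatorname{vol}K=2^N(H-\mathbb E\psi)$. So an estimate of $\log\operatorname{vol}K$ within $1/(200H)$ determines $\Pr[\mathcal F=1]$ within $0.02$.

To obtain this estimate, run the assumed algorithm on the $\ell$-fold product $K^\ell$. This gives $\log\operatorname{vol}K$ within
$$\frac{(\ell(N+1))^{1-c}}{\ell}\le(N+1)\,\ell^{-c},$$
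which is small enough for some $\ell=\mathrm{poly}(S)$. ∎

## References

[B] K. Ball. Volume ratios and a reverse isoperimetric inequality. *J. London Math. Soc.*, 1991.

[BeR] F. Bencs, G. Regts. Approximating the volume of a truncated relaxation of the independence polytope. Preprint, 2024.

[BF1] I. Bárány, Z. Füredi. Computing the volume is difficult. *Discrete Comput. Geom.*, 1987.

[BF2] I. Bárány, Z. Füredi. Approximation of the sphere by polytopes having few vertices. *Proc. AMS*, 1988.

[BR] A. Barvinok, M. Rudelson. A quick estimate for the volume of a polyhedron. arXiv:2112.06322.

[CFGZZ] X. Chen, W. Feng, H. Guo, X. Zhang, Z. Zou. Deterministic counting from coupling independence. arXiv, October 2024.

[CP] B. Carl, A. Pajor. Gelfand numbers of operators with values in a Hilbert space. *Invent. Math.*, 1988.

[D] D. Dadush. Faster deterministic volume estimation in the oracle model via thin lattice coverings. SoCG 2015.

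[DFK] M. Dyer, A. Frieze, R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM*, 1991.

[DV] D. Dadush, S. Vempala. Near-optimal deterministic algorithms for volume computation via M-ellipsoids. *PNAS*, 2013.

[E] G. Elekes. A geometric inequality and the complexity of computing volume. *Discrete Comput. Geom.*, 1986.

[G] E. Gluskin. Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. *Math. USSR-Sb.*, 1989.

[GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[GN] H. Guo, Vishvajeet N. Deterministic approximation for the volume of the truncated fractional matching polytope. arXiv:2409.07283.

[GS] D. Gamarnik, D. Smedira. Computing the volume of a restricted independent set polytope deterministically. arXiv:2312.03906.

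[Ka] D. Kane. A small PRG for polynomial threshold functions of Gaussians. FOCS 2011; arXiv:1104.1209.

[KM] Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. CCC 2022.

[Kn] H. Knothe. Contributions to the theory of convex bodies. *Michigan Math. J.*, 1957.

[L] L. Lovász. *An Algorithmic Theory of Numbers, Graphs and Convexity*. SIAM, 1986.

[M] A. Moitra. Approximate counting, the Lovász local lemma, and inference in graphical models. *J. ACM*, 2019.

[MW] C. Murray, R. Williams. Circuit lower bounds for nondeterministic quasi-polytime: an easy witness lemma for NP and NQP. STOC 2018.

[O] R. O'Donnell. *Analysis of Boolean Functions*, Chapter 11. Cambridge University Press, 2014.

[OSTK] R. O'Donnell, R. Servedio, L.-Y. Tan, D. Kane. Fooling Gaussian PTFs via local hyperconcentration. arXiv:2103.07809.

[Ro] M. Rosenblatt. Remarks on a multivariate transformation. *Ann. Math. Statist.*, 1952.

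[S] R. Stanley. Two poset polytopes. *Discrete Comput. Geom.*, 1986.

[T] Deterministic volume estimation of truncated hypercubes. arXiv:2605.19809.
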